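\documentclass[12pt, a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{facts}[equation]{Facts}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\oX}{\overline{X}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\colim}{colim}

\begin{document}

\title{EVERY TOPOS IS THE QUOTIENT OF A LOCALE BY A GROUP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The result of this paper is:

\emph{The $\infty$-topoi are exactly the $\infty$-categories of
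equivariant sheaves for actions of ordinary localic groups on locales.
The group can always be chosen contractible and completely metrizable.}

In particular, every Grothendieck topos is the category of equivariant
sheaves of sets for a group action. Thus the groupoid in the
representation theorem of Joyal and Tierney can be replaced by a group
acting on a locale. In this form the theorem holds for all
$\infty$-topoi, hypercomplete or not, with no higher groupoids.

As in Dubuc's localic Galois theory, a point is regarded
as a pro-object, and transitivity is required only on its finite stages.
We treat presheaves first, where the locale is a metrizable space, and
then the general case, where it may have no points.
\end{abstract}

\maketitle

\section*{INTRODUCTION}

For a localic group $G$ acting on a locale $X$, write
$$\Sh_G(X)=\lim\nolimits_{[n]\in\Delta}\Sh(G^n\times X)$$
for the $\infty$-category of equivariant sheaves of spaces. Our main
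result is:

\vspace{1ex}

\emph{Theorem B: An $\infty$-category is an $\infty$-topos if and only
if it is equivalent to $\Sh_G(X)$ for a localic group $G$ acting on a
locale $X$. One can choose $G$ contractible and completely metrizable,
and $X$ a sublocale of a completely metrizable space. The same holds for
Grothendieck topoi and equivariant sheaves of sets.}

\vspace{1ex}

Joyal and Tierney \cite{JT} represent every Grothendieck topos by a
localic \emph{groupoid}; see \cite{BM} and \cite{MW} for topological and
explicit versions. The problem we settle is how far one can go with a
\emph{group}. Groups suffice for connected atomic topoi with a point
(\cite{JT}, \cite{D}), and for topoi generated by decidable objects,
which are localic over the classifying topos of the infinite symmetric
group. For an arbitrary topos, Freyd obtains an embedding as an
exponential variety in a topos of the latter kind (\cite{F}; see
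\cite{J}, C5.4). The work closest to ours is that of Joyal and Moerdijk
\cite{JM1}, \cite{JM2}. They describe a topos as the sheaves on a locale
which are constant along certain paths, and the paths again form a
groupoid. As far as we know, Theorem B is new already for Grothendieck
topoi.

For $\infty$-topoi, the published results that we know concern special
classes. Lurie covers the hypercomplete ones by Boolean locales
(\cite{SAG}, A.4), and Hoyois develops Galois theory for locally
constant objects \cite{H}. Since automorphisms in an $\infty$-topos form
higher groups, one might expect higher groupoids to be needed. But the
topology of an ordinary group can carry the higher structure, as in
Milnor's construction of a topological group from a loop space \cite{M}.

\vspace{2ex}

Our plan resembles that of Dubuc \cite{D}. He regards a point as a
pro-object and, following Wraith \cite{W}, presents its locale of
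automorphisms by finite conditions. Transitivity is then a statement
about finite conditions, and it holds even if no actual automorphism
realizes them. A Galois theorem follows, and then the representation
theorem, without a descent theorem for geometric morphisms.

In our situation there is no distinguished point. We form a space of all
pro-objects indexed by the natural numbers, and let a group move their
finite initial segments. Transitivity now says that the initial segments
which precede a given tail form a contractible family. This gives:

\vspace{1ex}

\emph{Theorem A: Every presheaf $\infty$-topos is equivalent to
$\Sh_G(Y)$, for a contractible completely metrizable group $G$ acting on
a completely metrizable space $Y$.}

\vspace{1ex}

A general $\infty$-topos is cut out of a presheaf $\infty$-topos by
inverting maps which need not be monomorphisms, and passing to a
sublocale does not achieve this. We adjoin the inverses as new
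coordinates, one finite piece at a time. We arrange that each coordinate
is subject to finitely many open conditions, so that the group can still
move it. The passage to tails is modelled on tail equivalence for
Bratteli diagrams, and the finite pieces come from a version of the Rees
construction.

\vspace{2ex}

There are eight sections. The main constructions are in 3, 5 and 7.

\vspace{1ex}

1. The theorems on tails.

2. Preliminaries on locales and bundles.

3. The space of chains in a small $\infty$-category.

4. Presentations by functors with finite values.

5. The locale of chains of an $\infty$-topos.

6. Proof of theorems \ref{trans} and \ref{galois}.

7. The group of isotopies, and proof of theorem \ref{group}.

8. Characterization of the categories of equivariant sheaves.

\vspace{1ex}

Section 1 states the three theorems from which Theorem B follows, and
section 2 collects the tools. Section 3 proves the Galois theorem for
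presheaves. Section 4 puts an arbitrary $\infty$-topos in a convenient
form, section 5 constructs its locale, and section 6 proves transitivity
and the Galois theorem in general. The group is constructed in section 7,
and Theorems A and B are deduced in section 8.

\section{The theorems on tails}

We write $\cS$ for the $\infty$-category of spaces. Sheaves have values
in $\cS$ and are not assumed hypercomplete.

\begin{definition}
A \emph{bundle} is a map of locales $s:O\to Z$, where $O$ is open in
$\bB\times Z$ for a Banach space $\bB$, and $s$ is the projection. No
local triviality is assumed. It is \emph{acyclic} if $s^*$ is fully
faithful.

Given a sequence $X=X_0\to X_1\to\cdots$ of acyclic bundles, a
\emph{tail sheaf} is a sheaf on $X$ which is an inverse image from every
$X_n$.

Given an action $a:G\times X\to X$, a sheaf $F$ on $X$ is
\emph{invariant} if $a^*F$ is an inverse image along the projection
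$G\times X\to X$.
\end{definition}

Let $\cE$ be an $\infty$-topos. We shall construct locales
$X=X_0\to X_1\to\cdots$ and compatible geometric morphisms
$q:\Sh(X_n)\to\cE$ with the following properties.

\begin{theorem}[Transitivity]\label{trans}
Each $X_n\to X_{n+1}$ is an acyclic bundle.
\end{theorem}

\begin{theorem}[Galois Theorem]\label{galois}
The functor $q^*:\cE\to\Sh(X)$ is fully faithful, and its essential
image consists of the tail sheaves.
\end{theorem}

\begin{theorem}\label{group}
There is a contractible, completely metrizable group acting on $X$ whose
invariant sheaves are exactly the tail sheaves.
\end{theorem}

\section{Preliminaries on locales and bundles}

\begin{facts}\label{facts}
We use the following known results.

i) The functor $\Sh$ from locales to $\infty$-topoi preserves limits
(\cite{HTT}, 6.4.5). Products of $\infty$-topoi are tensor products of
presentable $\infty$-categories (\cite{HA}, 4.8.1.19). Cofiltered limits
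are limits of $\infty$-categories along direct images (\cite{HTT},
6.3.3.1). Hence, if $Z=\lim Z_n$ with projections $r_n$, every sheaf on
$Z$ satisfies $F\simeq\colim r_n^*r_{n*}F$.

ii) Countable limits of completely metrizable spaces are also limits in
locales (\cite{I} for products; equalizers are closed subspaces). In
particular, a completely metrizable group is a localic group.

iii) A family of opens closed under binary intersections has its union
as its colimit in $\Sh(Z)$. A basis closed under binary intersections is
a site for $\Sh(Z)$, and generates it under colimits.

iv) The functor $\cS\to\Sh(\mathbb{R})$ is fully faithful and has a left
adjoint (\cite{HA}, A.2). By tensoring,
$\Sh(Z)\to\Sh(\mathbb{R}\times Z)$ is fully faithful for every locale $Z$.
\end{facts}

\begin{proposition}\label{homotopy}
If $C$ is a contractible, completely metrizable space, then
$pr^*:\Sh(Z)\to\Sh(C\times Z)$ is fully faithful.
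\end{proposition}

\begin{proof}
Restriction to a point of $C$ is a left inverse of
$\Map(F,F')\to\Map(pr^*F,pr^*F')$. The other composite and the identity
are obtained by pulling back along a contraction
$\mathbb{R}\times C\to C$ and restricting to two values of the
parameter. By \ref{facts} iv) these two restrictions are inverse to the
same equivalence, so they are homotopic.
\end{proof}

Bundles are stable under pullback and composition. A \emph{box} in
$O\subset\bB\times Z$ is an open $C\times U\subset O$ with $C$ convex.
Boxes generate $\Sh(O)$ under colimits.

\begin{proposition}\label{bundle}
Let $s:O\to Z$ be a bundle.

1) $s^*$ has a left adjoint $s_!$, and $s_!(C\times U)=U$ for a box with
$C\neq\emptyset$. For a pullback $s':O'\to Z'$ along $g:Z'\to Z$, with
$g':O'\to O$, we have $s'_!g'^*\simeq g^*s_!$ and
$s^*g_*\simeq g'_*s'^*$.

2) (Projection formula) For $F\to F'$ and $H\to s^*F'$,
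$$s_!(H\times_{s^*F'}s^*F)\simeq s_!H\times_{F'}F.$$
Thus $s^*$ preserves internal homs, and $s$ is acyclic if and only if
$s_!1\simeq1$.

3) If $s$ is acyclic, a sheaf $H$ is an inverse image from $Z$ as soon
as $O$ is covered by boxes $C\times U$ on which $H$ is an inverse image
from $U$.
\end{proposition}

\begin{proof}
1) By \ref{homotopy}, the constant sheaf on a space $S$ has sections $S$
over any nonempty convex open of $\bB$. These opens generate, so
$\cS\to\Sh(\bB)$ has a left adjoint, which sends each of them to a
point. Tensor this adjunction with $\Sh(Z)$ and compose with the one for
the open inclusion of $O$. Both left adjoints commute with $g^*$. The
last formula follows by taking right adjoints.

2) Both sides preserve colimits in $H$, so let $H=C\times U$ with
$C\neq\emptyset$. The map $H\to s^*F'$ comes from a map $U\to F'$, and
both sides are $U\times_{F'}F$. In particular $s_!s^*F\simeq s_!1\times F$.

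3) The boxes $b$ with the stated property are closed under passing to
smaller boxes. Hence $\colim b=1$ and $\colim(H\times b)=H$. The
transformation $s_!(H\times b)\to s_!b$ is cartesian. By descent for
colimits in $\Sh(Z)$, and since $s_!1\simeq1$, we get
$s_!(H\times b)\simeq s_!H\times s_!b$. So $H\to s^*s_!H$ is an
equivalence over each $b$.
\end{proof}

We call $s_!1$ the \emph{shape} of the bundle. Its inverse image has a
\emph{tautological section}, the unit $1\to s^*s_!1$.

\begin{proposition}\label{average}
Let $Z=Z_0\to Z_1\to\cdots$ be acyclic bundles, with composites
$s_n:Z\to Z_n$. The endofunctor
$$\Pi=\colim_n s_n^*s_{n!}$$
of $\Sh(Z)$ preserves colimits and is the reflection onto the tail
sheaves. It inverts every map inverted by some $s_{n!}$. If $F\to F'$ is
a map of tail sheaves, then
$\Pi(H\times_{F'}F)\simeq\Pi H\times_{F'}F$ for all $H\to F'$.
\end{proposition}

\begin{proof}
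The functors $s_n^*s_{n!}$ are the reflections onto a decreasing
sequence of full subcategories closed under colimits, whose intersection
consists of the tail sheaves. This gives the first assertions. The last
one follows from \ref{bundle} 2) and the universality of colimits.
\end{proof}

We now replace a small $\infty$-category $D$ by an open subset of a
Banach space. There is a poset $Q$ with a localization $Q\to D$
(\cite{BK}; \cite{K}, 6.3.7). Let $P$ be the set of finite nonempty
totally ordered subsets of $Q$, ordered by inclusion. Let $u:P\to D$ be
the composite of $\max:P\to Q$ with the localization. For a functor $A$
from $D$ to a cocomplete $\infty$-category, left Kan extension gives
\begin{equation}\label{counit}
u_!u^*A\simeq A,\qquad\text{and hence}\qquad
\colim_P u^*A\simeq\colim_D A.
\end{equation}
This is clear for a localization. For $\max$, note that among the
$\sigma\subset Q_{\leq a}$ those which contain $a$ are cofinal, and that
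they have a least element.

Let $I$ be the poset of pairs $[\sigma,\tau]$ with $\sigma\subset\tau$
in $P$, where $[\sigma,\tau]\leq[\sigma',\tau']$ means
$\sigma\subset\sigma'\subset\tau'\subset\tau$. This is the twisted arrow
category, and colimits over it compute coends over $P$. Give $I$ the
topology of upward closed sets. Two principal opens meet in a principal
or empty open, so $\Sh(I\times Z)=\Fun(I,\Sh(Z))$.

In the Banach space $c_0(Q)$ consider the nonempty convex open sets
$$V_{[\sigma,\tau]}=\{x \mid x(a)>2 \text{ for } a\in\sigma,\;\;
x(a)<1 \text{ for } a\notin\tau\},$$
and let $V$ be their union. The map $V\to I$,
$x\mapsto[\{x>2\},\{x\geq1\}]$, is continuous, because the principal
open of $i$ has inverse image $V_i$. Thus any $\Phi:I\to\Sh(Z)$ defines
a sheaf on $V\times Z$, and for $pr:V\times Z\to Z$ we have
\begin{equation}\label{shape}
pr_!\Phi\simeq\colim_I\Phi .
\end{equation}
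Indeed, both sides preserve colimits, and the comparison map is an
equivalence on the generators, by \ref{bundle} 1).

\begin{proposition}\label{realize}
Every sheaf $F$ on a locale $Z$ is the shape of a bundle over $Z$.
\end{proposition}

\begin{proof}
Write $F=\colim_{d\in D}U_d$ with each $U_d$ open, and apply the
construction above to $D$. The functor
$[\sigma,\tau]\mapsto U_{u\sigma}$ is subterminal, so it defines an open
of $V\times Z$. Its shape is $F$ by (\ref{shape}) and (\ref{counit}).
\end{proof}

\section{The space of chains in a small $\infty$-category}

Fix a small $\infty$-category $D$, with $u$, $I$ and $V$ as above, and
put $\cF=\Fun(D,\cS)$. For $A\in\cF$, let $\widetilde A$ be the sheaf on
$V$ defined by $[\sigma,\tau]\mapsto A(u\sigma)$. For $d\in D$, let $K_d$
be the one defined by $[\sigma,\tau]\mapsto\Map(u\tau,d)$. Define a
colimit preserving functor
$$\lambda:\Sh(V)\to\cF,\qquad(\lambda H)(d)=pr_!(H\times K_d).$$
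By (\ref{shape}), $\lambda\widetilde A$ is the coend which computes
$u_!u^*A$. So $\lambda\widetilde A\simeq A$. Put
$TH=\widetilde{\lambda H}$.

Let $K$ be the sheaf on $V\times V$ defined by
$([\sigma,\tau],[\sigma',\tau'])\mapsto\Map(u\tau,u\sigma')$. Base change
along $V\to I$ gives $TH\simeq pr_{2!}(pr_1^*H\times K)$. The
equivalence $T\widetilde A\simeq\widetilde A$ is adjoint to the map
\begin{equation}\label{action}
pr_1^*\widetilde A\times K\longrightarrow pr_2^*\widetilde A
\end{equation}
given by the action of $u\sigma\to u\tau\to u\sigma'$.

By \ref{realize}, choose an open set $R\subset V\times\bB\times V$ with
shape $K$ over $V\times V$. Let $\alpha,\beta:R\to V$ be the two
projections. The projection formula gives $\beta_!\alpha^*\simeq T$.
Since $T1\simeq1$, the bundle $\beta$ is acyclic.

\begin{definition}
The \emph{space of chains} $Y$ is the space of sequences
$(x_0,y_0,x_1,y_1,\ldots)$ with $(x_n,y_n,x_{n+1})\in R$ for all $n$, in
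the product topology. We write $Y^n$ for the space of such sequences
$(x_0,\ldots,x_n)$ ending at $x_n$, and $Y_n$ for the space of those
starting at $x_n$.
\end{definition}

A point of $Y$ determines a sequence $d_0\to d_1\to\cdots$ in $D$, that
is, a pro-object of $D^{op}$. All these spaces are completely
metrizable, and
$$Y=\lim Y^n,\qquad Y^{n+1}=Y^n\times_V R,\qquad Y=Y^n\times_V Y_n.$$
The maps $Y_n\to Y_{n+1}$ and $x_n:Y^n\to V$ are composites of pullbacks
of $\beta$, so they are acyclic bundles.

For $A\in\cF$ put $A_n=x_n^*\widetilde A$. The tautological section of
$K$ over $R$ and the map (\ref{action}) give transition maps
$A_n\to A_{n+1}$. Define
\begin{equation}\label{p}
p^*A=A_\infty=\colim_n A_n .
\end{equation}
This functor preserves colimits and finite limits. It therefore defines
a geometric morphism $p:\Sh(Y)\to\cF$, which factors compatibly through
all the $\Sh(Y_n)$.

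\begin{theorem}\label{presheaf}
The functor $p^*$ is an equivalence between $\cF$ and the tail sheaves
on $Y$.
\end{theorem}

\begin{proof}
A sheaf $F$ on $Y$ is the same as the sequence of its direct images
$F^n$ on the $Y^n$. If $F$ is a tail sheaf, base change for
$Y=Y^n\times_V Y_n$ shows that each $F^n$ is an inverse image along
$x_n:Y^n\to V$. The converse holds since $F$ is the colimit of the
inverse images of the $F^n$.

For $r:Y^{n+1}\to Y^n$, base change gives
$(x_{n+1})_!\,r^*\simeq T\,(x_n)_!$. Hence
$r_*x_{n+1}^*\simeq x_n^*T'$, where $T'$ is right adjoint to $T$. The
functors $x_n^*$ are fully faithful, so the tail sheaves form the limit
of the tower of copies of $\Sh(V)$ along $T'$.

Equivalently (\cite{HTT}, 5.5.3), they form the colimit along $T$ in
presentable $\infty$-categories, and the canonical functor from the
first copy is $\Pi x_0^*$. This is also the colimit of
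$$\cF\longrightarrow\Sh(V)\xrightarrow{\;\lambda\;}\cF\longrightarrow
\Sh(V)\xrightarrow{\;\lambda\;}\cdots,$$
in which each composite $\cF\to\cF$ is an equivalence. So
$A\mapsto\Pi x_0^*\widetilde A$ is an equivalence onto the tail sheaves.
Finally,
$\Pi x_0^*\widetilde A\simeq\colim x_n^*T^n\widetilde A\simeq p^*A$.
\end{proof}

\section{Presentations by functors with finite values}

A functor to $\cS$ has \emph{finite values} if each of its values has
the homotopy type of a finite complex. The subtopos \emph{defined by} a
set of maps is the left exact localization which they generate. Note
that a left exact localization inverts a coproduct of maps if and only
if it inverts each summand.

\begin{proposition}\label{finite}
For every $\infty$-topos $\cE$ there are a small $\infty$-category $D$,
a map $f:A\to A'$ of functors $D\to\cS$ with finite values, and a
downward directed set of subterminal functors $L_m$, such that $\cE$ is
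equivalent to the subtopos of $\Fun(D,\cS)$ defined by $f$ and the maps
$L_m\to1$.
\end{proposition}

\begin{proof}
Write $\cE$ as the subtopos of some $\Fun(D^0,\cS)$ defined by a single
map $f^0:B\to B'$. We represent $D^0$ by a simplicial category and $f^0$
by a map of simplicial functors (\cite{HTT}, 4.2.4.4; by A.3.3.8 our
simplicial categories need not be fibrant).

Let $M$ be the free commutative monoid on the set of all simplices of
all the $D^0(c,d)$, $B(c)$ and $B'(c)$. In its natural order $M$ is
directed, and each element has finitely many predecessors. A composable
string of simplices $a_1,\ldots,a_k$ of mapping spaces, with $k\geq0$,
determines a map
$\Delta^{n_1}\times\cdots\times\Delta^{n_k}\to D^0(c,d)$. For $m\in M$,
let $D^0_m(c,d)$ be the union of the images of these maps over the
strings with $a_1+\cdots+a_k\leq m$. Define $B_m(d)\subset B(d)$ in the
same way, by strings which start with a simplex of $B$. Define $B'_m(d)$
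by strings which start with a simplex of $B'$ or, through $f^0$, of $B$.
All these simplicial sets are finite.

Let $D$ have objects $(d,m)$. The maps from $(c,m)$ to $(d,m')$ form
$D^0_{m'-m}(c,d)$ if $m\leq m'$, and there are none otherwise. The maps
$B_m(d)\to B'_m(d)$ give a map $f^1$ of functors on $D$ with finite
values.

For the projection $\pi:D\to D^0$, the left adjoint of $\pi^*$ is
$(\pi_!H)(d)=\colim_m H(d,m)$. This colimit is filtered. So $\pi_!$
preserves weak equivalences and finite homotopy limits, and we have
$\pi_!\pi^*=id$ and $\pi_!f^1=f^0$. Thus $\Fun(D^0,\cS)$ is a subtopos of
$\Fun(D,\cS)$. It consists of the functors which invert the arrows
$(d,m)\to(d,m')$ given by identities of $D^0$. In other words, it is the
localization at the corresponding maps $h_{(d,m')}\to h_{(d,m)}$ of
corepresentable functors.

Let $L_m(d,m')$ be a point if $m\leq m'$ and empty otherwise. Then
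$\pi_!L_m=1$. Let $f$ be the coproduct of $f^1$ and of all the maps
$$h_{(d,m')}\longrightarrow h_{(d,m)}\times L_{m'}\qquad(m\leq m').$$
By what we have just seen, $f$ and the $L_m\to1$ define $\cE$. At an
object $(e,m'')$, the target displayed above is empty unless
$m'\leq m''$ and $d$ is either $e$ or the source of a simplex occurring
in $m''$. Only finitely many triples $(d,m,m')$ qualify. So the source
and the target of $f$ have finite values.
\end{proof}

\section{The locale of chains of an $\infty$-topos}

From now on $\cE\subset\cF=\Fun(D,\cS)$, $f:A\to A'$ and $L_m$ are as in
\ref{finite}, and $Y$ is the space of chains in $D$. We often omit
inverse images from the notation.

Let $Z$ be a locale with a geometric morphism $\Sh(Z)\to\cF$, and
consider the subtopos of $\Sh(Z)$ defined by the inverse images of $f$
and of the $L_m\to1$. We call its objects \emph{$\cE$-local}, and the
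maps which it inverts \emph{$\cE$-equivalences}. These maps are stable
under colimits, finite limits, and inverse images over $\cF$. If
$\Sh(Z)\to\cF$ factors through $\cE$, they are equivalences.

We want to make $f_\infty:A_\infty\to A'_\infty$ invertible. On $Y_n$ let
$\Fill_n$ be the sheaf of diagonal fillers $A'_n\to A_\infty$ for the
square $f_n\to f_\infty$. That is, $\Fill_n$ is the fiber, over this
square, of the map of internal homs
\begin{equation}\label{fill}
\Hom(A'_n,A_\infty)\to
\Hom(A_n,A_\infty)\times_{\Hom(A_n,A'_\infty)}\Hom(A'_n,A'_\infty).
\end{equation}
Internal homs need not preserve $\cE$-equivalences. The next proposition
gets around this, and it is the reason for requiring finite values.

\begin{proposition}\label{witness}
On $Y_n$, the restriction map $\Fill_{n+1}\to\Fill_n$ factors through a
sheaf $W_n$ such that $W_n\to1$ is an $\cE$-equivalence.
\end{proposition}

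\begin{proof}
For $\Phi:I\to\Sh(Y_n)$, let $\langle\Phi\rangle$ be its inverse image
along the graph $Y_n\to I\times Y_n$ of the map
$Y_n\xrightarrow{x_n}V\to I$. The functor $\langle-\rangle$ preserves
colimits and finite limits, and it sends a constant functor to its
value. Writing $\Phi$ as a coend of generators, we get
$\langle\Phi\rangle\simeq\int^{i}x_n^*V_i\times\Phi(i)$. So
$\langle-\rangle$ sends pointwise $\cE$-equivalences to
$\cE$-equivalences.

For $B\in\cF$ and $F\in\Sh(Y_n)$ put
$$H(B,F)=\big\langle\,[\sigma,\tau]\mapsto F^{B(u\tau)}\,\big\rangle .$$
If $B$ has finite values, the cotensors $F^{B(u\tau)}$ are finite
limits, so $H(B,-)$ preserves $\cE$-equivalences. We construct maps,
natural in $B$ and $F$,
\begin{equation}\label{interleave}
\Hom(B_{n+1},F)\longrightarrow H(B,F)\longrightarrow\Hom(B_n,F).
\end{equation}
For the second, apply $\langle-\rangle$ to the evaluation
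$B(u\sigma)\times F^{B(u\tau)}\to F$.

For the first, let $h_d=\Map(d,-)$. The action $h_d\times B(d)\to B$
gives a map $\Hom(B_{n+1},F)\times(h_d)_{n+1}\to F^{B(d)}$, natural in
$d$. Put $d=u\tau$ and apply $\langle-\rangle$. We obtain
$$\Hom(B_{n+1},F)\times(x_n,x_{n+1})^*K\longrightarrow H(B,F),$$
and we insert the tautological section of $K$. By (\ref{action}), the
composite (\ref{interleave}) is restriction along the transition map
$B_n\to B_{n+1}$.

Now let $W_n$ be the fiber of
$$H(A',A_\infty)\to H(A,A_\infty)\times_{H(A,A'_\infty)}H(A',A'_\infty)$$
over the image of the square $f_{n+1}\to f_\infty$. This map is an
$\cE$-equivalence because $f_\infty$ is one. Hence so is $W_n\to1$. The
factorization comes from (\ref{fill}) and (\ref{interleave}).
\end{proof}

Let $\rho$ be the composite $W_{n+1}\to\Fill_{n+1}\to W_n$. By
\ref{realize}, choose a bundle $O_n\to Y_n$ with shape $W_n$, and call
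its Banach coordinate $w_n$. On $O_n\times_{Y_{n+1}}O_{n+1}$ the sheaf
$W_n$ has two sections: the tautological one, and the image under $\rho$
of the tautological section of $W_{n+1}$. Let $W'_n$ be the sheaf of
paths between them. The map $W'_n\to1$ is a pullback of the diagonal of
$W_n$, so it is an $\cE$-equivalence. Choose a bundle
$$O'_n\longrightarrow O_n\times_{Y_{n+1}}O_{n+1}$$
with shape $W'_n$, and call its Banach coordinate $w'_n$.

\begin{definition}\label{locale}
Let $\oX_n$ be the space of sequences $(z_k)_{k\geq n}$, with
$z_k=(x_k,y_k,w_k,w'_k)$, which satisfy the conditions defining $Y_n$
and those defining $O_k$ and $O'_k$ for all $k\geq n$. Let $X_n$ be the
intersection, in locales, of the open sets of $\oX_n$ which are the
inverse images of the $L_m$. We put $\oX=\oX_0$, and call $X=X_0$ the
\emph{locale of chains} of $\cE$. The geometric morphisms
$\Sh(X_n)\to\cF$ induced by $p$ are denoted $q$.
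\end{definition}

Let $Z^k$ be the space over $Y$ in which we retain only the additional
coordinates $w_0,\ldots,w_k$ and $w'_0,\ldots,w'_{k-1}$. Then
$\oX=\lim Z^k$ is completely metrizable. Each map in the tower
$Y\leftarrow Z^0\leftarrow Z^1\leftarrow\cdots$ is a composite of
pullbacks of the bundles $O_j$ and $O'_j$.

\section{Proof of theorems \ref{trans} and \ref{galois}}

\begin{proposition}\label{lands}
The geometric morphism $q:\Sh(X_n)\to\cF$ factors through $\cE$.
\end{proposition}

\begin{proof}
The maps $L_m\to1$ are inverted by definition. On $X_n$ we have, for
each $k\geq n$, a section of $W_k$, and a path from it to the image
under $\rho$ of the section of $W_{k+1}$. By \ref{witness} these give
fillers of the squares $f_k\to f_\infty$ in $\Sh(X_n)$, and a path from
each filler to the restriction of the next. This is a point in the limit
of the tower of spaces of fillers. Since $f_\infty=\colim f_k$, that
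limit is the space of fillers of the identity square of $f_\infty$. Such
a filler is an inverse of $f_\infty=q^*f$.
\end{proof}

\begin{corollary}[Theorem \ref{trans}]
Each $X_n\to X_{n+1}$ is an acyclic bundle.
\end{corollary}

\begin{proof}
We pass from $X_{n+1}$ to $X_n$ by adjoining $(x_n,y_n)$, then $w_n$,
then $w'_n$. The first step is a pullback of $Y_n\to Y_{n+1}$. The other
two are bundles whose shapes are inverse images of $W_n$ and $W'_n$.
Their bases lie over $X_{n+1}$, so these shapes are terminal by
\ref{lands}.
\end{proof}

\begin{theorem}\label{faithful}
The functor $q^*:\cE\to\Sh(X)$ is fully faithful.
\end{theorem}

\begin{proof}
We use the main theorem of \cite{ABFJ}: the subtopos defined by a set of
maps consists of the objects which are local for all base changes of the
iterated diagonals of these maps, the maps themselves included. For
$\cE$-local sheaves, all these iterated diagonals are inverse images
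from $\cF$.

Consequently, an inverse image functor over $\cF$ preserves $\cE$-local
objects if it has a left adjoint satisfying the projection formula.
Indeed, that adjoint sends a base change of one of these diagonals to a
base change of the same diagonal. This applies to bundles by
\ref{bundle} 2), and to $p$ by \ref{average} and \ref{presheaf}.

Let $B\in\cE\subset\cF$. Its inverse images on $Y$, and on all the
intermediate spaces in the tower of the $Z^k$, are therefore
$\cE$-local. If $s$ is one of the bundles composing this tower and $F$
is $\cE$-local on its base, then
$$s_*s^*F\simeq\Hom(s_!1,F)\simeq F,$$
because $s_!1\to1$ is an $\cE$-equivalence. So the inverse images $F^k$
of $B$ on the $Z^k$ are compatible under direct images. By \ref{facts}
i) they are the direct images of a sheaf $\overline F$ on $\oX$, and
$\overline F$ is the inverse image of $B$.

Since $F^k$ is $\cE$-local, the map
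$\overline F\to\Hom(L_m,\overline F)$ has an invertible direct image on
each $Z^k$, so it is an equivalence. By \ref{facts} i), applied to the
cofiltered intersection defining $X$, the sheaf $\overline F$ is the
direct image of its restriction $q^*B$ to $X$. Thus
$q_*q^*B\simeq p_*p^*B\simeq B$, by way of the units.
\end{proof}

\begin{theorem}\label{onto}
The tail sheaves on $X$ are exactly the sheaves $q^*B$.
\end{theorem}

\begin{proof}
The morphism $q$ factors through every $X_n$, so each $q^*B$ is a tail
sheaf. By \ref{faithful} these sheaves are closed under colimits. Write
$t_n:X\to X_n$ and $s_n:Y\to Y_n$ for the projections, and $\Pi^X$,
$\Pi^Y$ for the functors of \ref{average}. It is enough to show that
$\Pi^X$ sends a generating family of $\Sh(X)$ into the image of $q^*$.
We use the sheaves $H|_X$, for $H\in\Sh(Z^k)$ and $k\geq0$.

Let $c:Z^k\to Y$ be the projection, and let $n>k$. Factor $t_n$ as
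$$X\longrightarrow Z^k\times_{Y_n}X_n\longrightarrow Y\times_{Y_n}X_n
\longrightarrow X_n .$$
The first two maps are composites of pullbacks of the $O_j$ and $O'_j$
to locales over $X_n$. They are acyclic bundles by \ref{lands}. Base
change now gives two facts:

a) The functor $t_{n!}$ inverts the restriction to $X$ of the unit
$H\to c^*c_!H$.

b) For any $H'\in\Sh(Y)$, the functor $t_{n!}$ inverts the restriction
to $X$ of the unit $H'\to s_n^*s_{n!}H'$.

In both cases the map in question is the inverse image, along an acyclic
bundle, of the unit of the following acyclic bundle in a factorization
of $t_n$.

So $\Pi^X$ inverts these maps. Taking $H'=c_!H$ and the colimit over
$n$, we get
$$\Pi^X(H|_X)\simeq\Pi^X\big((\Pi^Yc_!H)|_X\big).$$
By \ref{presheaf}, $\Pi^Yc_!H\simeq p^*B$ for some $B\in\cF$. The right
side is then $\Pi^Xq^*B\simeq q^*B$, and by \ref{lands} we may replace
$B$ by its reflection in $\cE$.
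\end{proof}

Theorems \ref{faithful} and \ref{onto} together are theorem
\ref{galois}.

\section{The group of isotopies, and proof of theorem \ref{group}}

Let $\bB_k$ be the Banach space in which $z_k$ varies. By \ref{locale},
there are open sets $\Omega_k\subset\prod_j\bB_j$ such that membership
in $\Omega_k$ depends only on the coordinates $j\geq k$, and $\oX_n$ is
defined by the conditions $\Omega_k$ for $k\geq n$. So each coordinate
is subject to finitely many conditions. Put
$$\|z\|_k=\sup_{j\geq k}|z_j|\in[0,\infty],\qquad
\delta_k(z)=\min\big(1,\;\inf\{\|z-z'\|_k \mid z'\notin\Omega_k\}\big).$$
Then $\delta_k$ is positive on $\Omega_k$, and $1$-Lipschitz for
$\|\;\|_k$. For $0<\varepsilon\leq1/2$ let
$$N_\varepsilon=\{(z,z')\in\oX\times\oX \mid
\|z-z'\|_k\leq\varepsilon\,\delta_k(z)\text{ for all }k\}.$$
If $z\in\oX$, these inequalities by themselves force $z'\in\oX$.

We have $N_\varepsilon^{-1}\subset N_{2\varepsilon}$ and
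$N_\varepsilon\circ N_\varepsilon\subset N_{3\varepsilon}$ for small
$\varepsilon$. So the $N_\varepsilon$ define a metrizable uniformity,
finer than the product uniformity. It is complete: a Cauchy sequence
converges in each coordinate, and the inequalities pass to the limit.
Fix a bounded metric $d$ for this uniformity. \emph{The topology of
$\oX$ remains the product topology.}

\begin{definition}
Let $G_0$ be the group of homeomorphisms $g$ of $\oX$ such that $g$ and
$g^{-1}$ are uniformly continuous for $d$, with the topology of uniform
convergence for $d$. The \emph{group of isotopies} $G$ is the group of
continuous paths $\gamma:[0,1]\to G_0$ with $\gamma(0)=1$, with the
compact-open topology. It acts on $\oX$ through $\gamma(1)$.
\end{definition}

\begin{proposition}\label{complete}
$G$ is a contractible, completely metrizable topological group, and its
action on $\oX$ is continuous.
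\end{proposition}

\begin{proof}
The metric $\bar d(g,h)=\sup_z d(gz,hz)$ is right invariant. If
$g_i\to g$ and $h_i\to h$, then
$$\bar d(g_ih_i,gh)\leq\bar d(g_i,g)+\bar d(gh_i,gh),\qquad
\bar d(g_i^{-1},g^{-1})=\bar d(g^{-1}g,g^{-1}g_i).$$
These tend to $0$ by the uniform continuity of $g$ and $g^{-1}$. So
$G_0$ is a topological group.

It is complete for $\bar d(g,h)+\bar d(g^{-1},h^{-1})$. Indeed, a Cauchy
sequence and the sequence of its inverses converge uniformly to mutually
inverse, uniformly continuous maps. These are continuous for the product
topology, since each coordinate converges uniformly. For the same
reason, $g_i\to g$ and $z_i\to z$ imply $g_iz_i\to gz$.

These properties pass to the path group $G$, which is contracted by
$\gamma(t)\mapsto\gamma(st)$.
\end{proof}

\begin{proposition}\label{invariant}
For every $B\in\cF$, the sheaf $B_\infty$ on $\oX$ is invariant.
\end{proposition}

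\begin{proof}
Extend paths to $\mathbb{R}$ by constants, and let
$e:\mathbb{R}\times G\times\oX\to\oX$ be $e(t,\gamma,z)=\gamma(t)z$. It
suffices to show that $e^*B_\infty$ is an inverse image from
$G\times\oX$, for then its restrictions to $t=0$ and $t=1$ agree. By
\ref{bundle} 3) we may work on $J\times U\times\oX$, where the interval
$J$ and the open $U\subset G$ are so small that
$(\gamma(t)z,\gamma(t')z)\in N_{1/2}$ for all $t,t'\in J$, $\gamma\in U$
and $z\in\oX$.

Define $e'(t,t',\gamma,z)$ by taking its coordinates of even index from
$\gamma(t)z$ and those of odd index from $\gamma(t')z$. This point
satisfies the inequalities of $N_{1/2}$ relative to $\gamma(t)z$. So $e'$
is a continuous map $J\times J\times U\times\oX\to\oX$.

Computing the colimit (\ref{p}) over even $n$ writes $e'^*B_\infty$ as a
colimit of inverse images along the projection which forgets $t'$. That
inverse image functor is fully faithful and preserves colimits, so
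$e'^*B_\infty$ lies in its image. Using odd $n$, the same holds for the
projection which forgets $t$. Restricting to a fixed value of $t'$, we
conclude that $e'^*B_\infty$ is an inverse image from $U\times\oX$. Now
restrict to $t=t'$.
\end{proof}

Taking $B=L_m$, we see that the open sets which define $X$ are
invariant. So $G$, regarded as a localic group, acts on their
intersection $X$.

The next proposition is the local transitivity of $G$ on initial
segments. We give finite products of Banach spaces the maximum norm.

\begin{proposition}\label{moves}
Let $z\in\oX$ and $n\geq1$, and write $z_{<n}=(z_0,\ldots,z_{n-1})$.
There are a box $C\times U$ around $z$ in the bundle $\oX\to\oX_n$ and a
continuous map $C\to G$, $c\mapsto\gamma_c$, such that
$\gamma_c\cdot(z_{<n},\zeta)=(c,\zeta)$ for all $c\in C$ and $\zeta\in U$.
\end{proposition}

\begin{proof}
Choose $l>n$ and $0<r<1$ as follows. Let $S(r)$ be the set of points of
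$\prod\bB_j$ whose first $l$ coordinates are at distance less than $r$
from those of $z$. We require
$S(3r)\subset\Omega_0\cap\cdots\cap\Omega_{n-1}$. Then $\delta_k\geq r$
on $S(2r)$ for $k<n$.

Take a $(1/r)$-Lipschitz function $\chi$ of the first $l$ coordinates,
with values in $[0,1]$, equal to $1$ on $S(r)$ and to $0$ outside
$S(2r)$. For $v\in\bB_0\times\cdots\times\bB_{n-1}$ with $|v|<r/2$ put
$$g_v(z')=z'+\chi(z')\,v .$$
This differs from the identity by a $1/2$-Lipschitz map of the first $l$
coordinates. So $g_v$ is a homeomorphism, and it and its inverse are
$2$-Lipschitz for $\|\;\|_0$. It fixes the complement of $S(2r)$ and all
the coordinates $j\geq n$. Hence it preserves every $\Omega_k$, and so
$\oX$.

Let $g=g_v^{\pm1}$ and $(z',z'')\in N_\varepsilon$. Applying $g$ does
not affect the inequalities with $k\geq n$, nor any inequality when both
points lie outside $S(2r)$. In the remaining case $k<n$ and one of the
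points lies in $S(2r)$. Then $\delta_k(gz')\geq r/2$, while
$\|gz'-gz''\|_k\leq2\varepsilon$. So $g$ is uniformly continuous for
$d$, and $g_v\in G_0$.

Similarly, $(g_vz',g_{v'}z')\in N_{|v-v'|/r}$ for all $z'\in\oX$ when
$v'$ is close to $v$. So $v\mapsto g_v$ is continuous. Let $C$ be the
ball of radius $r/2$ around $z_{<n}$, let
$U=\{\zeta\in\oX_n\mid(z_{<n},\zeta)\in S(r)\}$, and put
$\gamma_c(t)=g_{t(c-z_{<n})}$.
\end{proof}

\begin{corollary}[Theorem \ref{group}]\label{groupproof}
A sheaf on $X$ is invariant under $G$ if and only if it is a tail sheaf.
\end{corollary}

\begin{proof}
Tail sheaves are invariant by \ref{onto} and \ref{invariant}.
Conversely, let $F$ be invariant. The boxes of \ref{moves} restrict to
boxes $C\times U'$, with $U'=U\cap X_n$, which cover $X$. The inclusion
of such a box is the composite
$$C\times U'\longrightarrow G\times X\xrightarrow{\;a\;}X,$$
where the first map is the product of $c\mapsto\gamma_c$ and
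$\zeta\mapsto(z_{<n},\zeta)$. So on this box $F$ is an inverse image
from $U'$. By \ref{trans} and \ref{bundle} 3), $F$ is an inverse image
from $X_n$.
\end{proof}

\section{Characterization of the categories of equivariant sheaves}

For a contractible group, equivariance is a property of a sheaf.

\begin{proposition}\label{property}
Let a contractible, completely metrizable group $G$ act on a locale $Z$.
The forgetful functor $\Sh_G(Z)\to\Sh(Z)$ is an equivalence onto the
invariant sheaves.
\end{proposition}

\begin{proof}
If $F$ is invariant, restriction to the unit of $G$ shows that
$a^*F\simeq pr^*F$. So the inverse images of $F$ along the $n+1$ vertex
maps $G^n\times Z\to Z$ are all equivalent. Let
$\mathcal{C}^n\subset\Sh(G^n\times Z)$ be the full subcategory of the
sheaves obtained in this way from invariant sheaves. The $\mathcal{C}^n$
form a cosimplicial subdiagram. By \ref{homotopy} the vertex maps induce
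equivalences $\mathcal{C}^0\simeq\mathcal{C}^n$, so all the functors in
this subdiagram are equivalences, and its limit is $\mathcal{C}^0$. The
components of any equivariant sheaf lie in the $\mathcal{C}^n$. Hence
this limit is all of $\Sh_G(Z)$.
\end{proof}

\begin{theorem}[Theorem A]
For a small $\infty$-category $D$ with space of chains $Y$, there is a
contractible, completely metrizable group $G$ acting on $Y$ with
$\Fun(D,\cS)\simeq\Sh_G(Y)$.
\end{theorem}

\begin{proof}
Section 7 applies with $X_n=\oX_n=Y_n$ and $z_k=(x_k,y_k)$, using
\ref{presheaf} in place of \ref{onto}. So the invariant sheaves on $Y$
are the tail sheaves. Apply \ref{presheaf} and \ref{property}.
\end{proof}

\begin{theorem}[Theorem B]
An $\infty$-category is an $\infty$-topos if and only if it is
equivalent to $\Sh_G(X)$ for a localic group $G$ acting on a locale $X$.
One can choose $G$ contractible and completely metrizable, and $X$ a
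sublocale of a completely metrizable space. The same holds for
Grothendieck topoi and equivariant sheaves of sets.
\end{theorem}

\begin{proof}
$\Sh_G(X)$ is a limit of $\infty$-topoi along inverse image functors, so
it is an $\infty$-topos (\cite{HTT}, 6.3.2.3). Conversely, given $\cE$,
theorems \ref{galois} and \ref{group} identify it with the invariant
sheaves on its locale of chains. By \ref{property} these form
$\Sh_G(X)$.

The Grothendieck topoi are exactly the categories of $0$-truncated
objects of $\infty$-topoi (\cite{HTT}, 6.4.1.5). The $0$-truncated
objects of $\Sh_G(X)$ form the limit of the categories of sheaves of
sets on the $G^n\times X$, which is the usual category of equivariant
sheaves of sets.
\end{proof}

\end{document}
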